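\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\std}{\mathrm{std}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}

\title{Hypersurfaces which cannot be made of contact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 3$ we construct closed $(2n-1)$-manifolds which embed smoothly into $\R^{2n}$ but have no contact type embedding into the standard symplectic $\R^{2n}$.
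\end{abstract}

\section{Introduction}

\subsubsection*{Contact type hypersurfaces}

Let $(X,\om)$ be a symplectic manifold of dimension $2n\geq 4$. A hypersurface $Y\subset X$ is of \emph{contact type} if near $Y$ there is a vector field $Z$ such that
\begin{itemize}
\item[-] $Z$ is transverse to $Y$, and
\item[-] $L_Z\om=\om$.
\end{itemize}
The field $Z$ need not extend to $X$. All manifolds and embeddings below are smooth, and hypersurfaces are closed and connected unless we say otherwise.

Mark and Tosun ask which closed manifolds occur, up to diffeomorphism, as contact type hypersurfaces in $(\R^{2n},\om_\std)$, see \cite{MT1} and \cite[Question 1.1]{MT2}. Such a manifold must embed smoothly, and the first thing to decide is whether this is enough. For $n=2$ it is not \cite{NS,MT1}. For $n\geq 3$ it was not known, to our knowledge, even whether every hypersurface in $\R^{2n}$ is \emph{isotopic} to one of contact type. The existence of a contact structure is not an issue: a hypersurface in $\R^{2n}$ is almost contact, and hence carries a contact structure by \cite{BEM}.

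We show that a smooth embedding is not enough in any dimension.

\begin{thm}\label{thm:main}
For every $n\geq 3$ there is a closed connected manifold $Y$ of dimension $2n-1$ such that
\begin{itemize}
\item $Y$ embeds smoothly into $\R^{2n}$;
\item no hypersurface of contact type in $(\R^{2n},\om_\std)$ is homotopy equivalent to $Y$.
\end{itemize}
For each $n$ these manifolds represent infinitely many homotopy types.
\end{thm}

The proof has two parts. The symplectic part, Theorem \ref{thm:onto} below, restricts the domain bounded by a contact type hypersurface. The topological part produces manifolds for which this restriction fails in every embedding. It relies on the following theorem of Stallings \cite[Theorem 3.4]{St}. For a group $P$ set $P_1=P$ and $P_{j+1}=[P,P_j]P_j^2$.

\begin{thm}\label{thm:stallings}
Suppose that a homomorphism $P\to Q$ induces an isomorphism on $H_1(\,\cdot\,;\F)$ and an epimorphism on $H_2(\,\cdot\,;\F)$. Then it induces isomorphisms $P/P_j\to Q/Q_j$ for all $j$. In particular, it is injective if $P$ is residually a finite $2$-group.
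\end{thm}

\subsubsection*{Convex domains}

We call a compact connected domain $W\subset(X,\om)$ with smooth boundary \emph{convex} if near $\p W$ there are an $\om$-tame almost complex structure $J$ and a function $f$ without critical points such that $W$ is given there by $f\leq 0$ and $f$ is strictly plurisubharmonic, i.e.\ $-d(df\circ J)(v,Jv)>0$ for $v\neq0$.

The domain $W$ bounded by a contact type hypersurface $Y\subset\R^{2n}$ is convex. Indeed, the form $\alpha=\iota(Z)\om_\std|_Y$ differs by a closed form from the restriction of a global primitive of $\om_\std$. By Stokes' theorem $\int_Y\alpha\wedge\om_\std^{n-1}=\int_W\om_\std^n>0$, so $Z$ points out of $W$. Near $Y$ we then have $\om_\std=d(e^s\alpha)$, and we can take a cylindrical $J$ and $f=e^s-1$.

We say that a connected symplectic manifold is \emph{standard at infinity} if it is the union of a compact domain and a copy of the complement of a ball in $(\R^{2n},\om_\std)$.

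\begin{thm}\label{thm:onto}
Let $(X,\om)$ be a symplectic manifold of dimension $2n\geq 4$ which is standard at infinity and satisfies $[\om]|_{\pi_2(X)}=0$. Let $W\subset X$ be a convex domain with connected boundary. Then the inclusion homomorphism $\pi_1(\p W)\to\pi_1(W)$ is surjective.
\end{thm}

This already shows that some isotopy classes contain no contact type hypersurface.

\begin{cor}\label{cor:knots}
For every $n\geq2$ there are infinitely many isotopy classes of hypersurfaces in $\R^{2n}$, all diffeomorphic to $S^1\times S^{2n-2}$, which contain no hypersurface of contact type.
\end{cor}

\begin{proof}
Take a knotted sphere $S^{2n-2}\subset S^{2n}=\R^{2n}\cup\{\infty\}$ which passes through $\infty$ and whose group is not cyclic. Its exterior is a compact domain $W\subset\R^{2n}$ with $\pi_1(\p W)=\Z$, so $\pi_1(\p W)\to\pi_1(W)$ is not surjective. This property and the group $\pi_1(W)$ are invariant under isotopy. Iterated spins of torus knots give infinitely many such groups.
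\end{proof}

\begin{remark}
1. Corollary \ref{cor:knots} says nothing about diffeomorphism types, since $S^1\times S^{2n-2}$ has other embeddings which are of contact type. The difficulty in Theorem \ref{thm:main} is that one has to control both complementary regions of every embedding $Y\subset S^{2n}$.

2. A weak symplectic filling is convex in our sense \cite[Theorem D]{MNW}. Hence the proof of Theorem \ref{thm:main} also excludes weak contact type embeddings. It applies to every symplectic form on $\R^{2n}$ which equals $\om_\std$ outside a compact set.

3. We do not classify contact type hypersurfaces. In particular, we do not know whether for $n\geq3$ every domain in $\R^{2n}$ which satisfies the conclusion of Theorem \ref{thm:onto} is isotopic to a convex one.
\end{remark}

\subsubsection*{Historical remarks}

Contact type hypersurfaces were introduced by Weinstein \cite{We}. In the positive direction, Cieliebak and Eliashberg \cite{CE} proved that for $n\geq3$ a domain in $\R^{2n}$ built of handles of index $\leq n$ is isotopic to a Weinstein domain. The obstructions of Nemirovski and Siegel \cite{NS} and of Mark and Tosun \cite{MT1} are specific to $\R^4$. In higher dimensions there are obstructions to embedding a \emph{given} contact structure, see for instance \cite{CF,Zh}.

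The study of fillings by means of holomorphic lines goes back to Gromov \cite{Gr} and to Eliashberg, Floer and McDuff \cite{McD}. The result closest to Theorem \ref{thm:onto} is due to Barth, Geiges and Zehmisch \cite{BGZ}, who proved $\pi_1$-surjectivity for symplectically aspherical fillings of subcritically Stein fillable contact manifolds. For certain fillings of a general contact type hypersurface, Oancea and Viterbo \cite{OV} proved surjectivity in homology, and it is shown in \cite[Section 3.4]{BGZ} that the image of $\pi_1(\p W)$ \emph{normally} generates $\pi_1(W)$. These last two properties hold for the domain bounded by any smooth hypersurface in $\R^{2n}$, so they do not restrict its isotopy class. Our proof of Theorem \ref{thm:onto} applies McDuff's argument for connectedness of the boundary \cite{McD} to a covering of $W$. A similar auxiliary non-compact manifold is used in \cite{ABW} to study non-separating hypersurfaces.

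Embeddings which are $\pi_1$-surjective onto the complementary regions were studied for $3$-manifolds in $S^4$ by Hillman \cite{Hi}. Non-surjective homomorphisms which satisfy the hypothesis of Stallings' theorem, such as the one in Section \ref{sec:group}, are familiar from the homology localization of groups, see \cite{Le,CO}. The surgery argument in Section \ref{sec:realize} is in the spirit of Kervaire's construction of homology spheres \cite{Ke}.

\section{Symplectic and topological preliminaries}

Homology is taken with integer coefficients unless others are indicated. We write $BG$ for a $K(G,1)$-complex.

\subsection{Lifting holomorphic lines}

\begin{proof}[Proof of Theorem \ref{thm:onto}]
Denote $Y:=\p W$.

{\sl The space of lines.} Take a round sphere in the standard end of $X$ which encloses $W$, discard its exterior and collapse its Hopf circles. We get a closed symplectic manifold $\overline X$ containing $H=\CP^{n-1}$. The complement $\overline X\setminus H$ is an open subset of $X$, and $H$ has a closed neighborhood $\mathcal N$, disjoint from $W$, which is identified with a neighborhood of a hyperplane in $\CP^n$.

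Let $f$ be as in the definition of convexity, and fix a compact collar $\{-\eps\leq f\leq0\}$ of $Y$ in $W$ on which $f$ is strictly plurisubharmonic. Among the tame almost complex structures on $\overline X$ which are standard on $\mathcal N$, those for which $f$ is strictly plurisubharmonic on this collar form a non-empty open set. Let $J$ belong to this set.

Every non-constant $J$-holomorphic sphere meets $H$, because $[\om]|_{\pi_2(X)}=0$. Its intersection number with $H$ is positive, whether or not it is contained in $H$. Let $L$ be the homology class of a line in $H$. Since $L\cdot H=1$, all spheres in the class $L$ are simple and no bubbling occurs.

Spheres in the class $L$ which are contained in $\mathcal N$ are projective lines. For them $u^*T\overline X=\OO(2)\oplus\OO(1)^{n-1}$, so they are regular. All other spheres pass through the region where $J$ may be perturbed. Hence, by the standard transversality and compactness theorems \cite[Chapters 3 and 5]{MS}, we can choose $J$ so that the space $\MM$ of parametrized spheres in the class $L$ is a manifold, and $\MM/PSL_2(\mathbb C)$ is a closed manifold of dimension $4n-4$. Thus
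$$E:=(\MM\times\CP^1\times\CP^1)/PSL_2(\mathbb C)$$
is a closed $4n$-manifold, with an evaluation map $\mathrm{ev}:E\to\overline X\times\overline X$.

Fix distinct points $x,x'\in H$. A sphere in the class $L$ through both points must lie in $H$, so it is the line through them. For this line $H^1(u^*T\overline X\otimes\OO(-2))=0$. Therefore $(x,x')$ is a regular value of $\mathrm{ev}$ with exactly one preimage.

{\sl A partial covering.} Suppose that $\pi_1(Y)\to\pi_1(W)$ is not surjective. Let $\wh W\to W$ be the connected covering which corresponds to its image. One component $Y_0$ of $\p\wh W$ is mapped diffeomorphically onto $Y$. The rest $Y':=\p\wh W\setminus Y_0$ is non-empty, since the covering has more than one sheet. Set
$$\wh X:=(\overline X\setminus\Int W)\mathop{\cup}\limits_{Y=Y_0}(\wh W\setminus Y').$$
This is a connected non-compact manifold without boundary. It comes with a local diffeomorphism $p:\wh X\to\overline X$ which is one-to-one over $\mathcal N$.

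Call $u\in\MM$ \emph{liftable} if $u=p\circ\wh u$ for a continuous map $\wh u:\CP^1\to\wh X$. The lift is unique because $u$ meets $H$. Liftability is an open condition, since $p$ is a local diffeomorphism and $\CP^1$ is compact.

We claim that it is also closed. Let $C\subset\wh W$ be the union of those components of the preimage of $\{-\eps<f\leq0\}$ which meet $Y'$. A lift $\wh u$ cannot meet $C$. Otherwise $\wh u^{-1}(C)$ would be a non-empty proper open subset of $\CP^1$. The subharmonic function $f\circ u$ would exceed $-\eps$ on this subset and equal $-\eps$ on its boundary, contradicting the maximum principle.

Now let liftable spheres $u_j$ converge to $u$ in $\MM$. Pull back a Riemannian metric from $\overline X$ to the manifold with boundary $\wh X\cup Y'$. Since $\wh W$ covers a compact manifold, closed balls in this metric are compact. The maps $\wh u_j$ are uniformly Lipschitz and meet the compact set $H$, so a subsequence converges uniformly. The limit avoids the open neighborhood $C$ of $Y'$. Hence it is a lift of $u$ to $\wh X$, which proves the claim.

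It follows that the liftable spheres make up a union $\wh E$ of components of $E$, and that $\mathrm{ev}$ lifts to a map $\wh E\to\wh X\times\wh X$. The line through $x$ and $x'$ is liftable, so this map has degree $1$ modulo $2$. But a map from a closed manifold to a connected non-compact manifold has degree $0$.
\end{proof}

\subsection{Hypersurfaces with a given fundamental group}\label{sec:realize}

Let $G$ be a group and $c\in H_{N-1}(G)$. We say that a closed connected $(N-1)$-manifold $Y$ has \emph{type} $(G,c)$ if, for some orientation of $Y$, there is a map $Y\to BG$ which is an isomorphism on $\pi_1$ and sends $[Y]$ to $c$. This property is homotopy invariant.

Given homomorphisms $\alpha:G\to A$ and $\alpha':G\to A'$, consider the double mapping cylinder
$$\mathcal Z=BA\cup (BG\times[0,1])\cup BA'.$$
Let $\delta:\pi_N(\mathcal Z)\to H_N(\mathcal Z)\to H_{N-1}(G)$ be the Hurewicz homomorphism followed by the Mayer--Vietoris boundary map.

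\begin{lemma}\label{lm:realize}
Let $N\geq6$ be even. Suppose that $G$, $A$ and $A'$ are finitely presented and that $\mathcal Z$ is $2$-connected. Then for every $c$ in the image of $\delta$ there is a hypersurface of type $(G,c)$ in $\R^N$.
\end{lemma}

\begin{proof}
We use the first step of surgery below the middle dimension, see \cite[Chapter 1]{Wa}. Let $P$ be a non-empty compact spin manifold of dimension $\geq5$ with a map to $B\pi$, where $\pi$ is finitely presented. Then finitely many spin surgeries over $B\pi$, along spheres of dimensions $0$ and $1$ in $\Int P$, make $P$ connected and the map an isomorphism on $\pi_1$.

{\sl Adjusting the fundamental groups.} Let $c=\delta[F]$. We may assume that $F:S^N\to\mathcal Z$ is transverse to $BG\times\frac12$ with non-empty preimage. This preimage $Y_0$ is a possibly disconnected hypersurface which represents $c$.

Apply the surgery procedure to $Y_0\to BG$. Let $Y$ be the result and $T$ the trace. Then $Y$ has type $(G,c)$. Replace a bicollar of $Y_0$ in $S^N$ by $T\cup_YT$; this amounts to surgery on $S^N$ along the same spheres. Next apply the procedure to the two sides of $Y$, which map to $BA$ and $BA'$. We obtain a closed spin manifold $\Sigma=W\cup_YW'$ with a map to $\mathcal Z$ which respects the decompositions and identifies
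$$\pi_1(Y)=G,\qquad\pi_1(W)=A,\qquad\pi_1(W')=A'.$$
By van Kampen's theorem $\pi_1(\Sigma)=\pi_1(\mathcal Z)=1$. There is a cobordism from $S^N$ to $\Sigma$ with handles of index $1$ and $2$ only, and it has the same homology as $\Sigma$ in degrees $\leq N-3$. Hence $H_2(\Sigma)$ is free and $H_j(\Sigma)=0$ for $3\leq j\leq N-3$.

{\sl Moving $H_2(\Sigma)$ to one side.} Since $H_2(\mathcal Z)=0$, the Mayer--Vietoris map
$$H_j(G)\to H_j(A)\oplus H_j(A')$$
is injective for $j=1$ and surjective for $j=2$. By the first property, every class in $H_2(\Sigma)$ is a sum $w+w'$ with $w\in H_2(W)$ and $w'\in H_2(W')$. Recall Hopf's exact sequence
$$\pi_2(P)\to H_2(P)\to H_2(\pi_1(P))\to0.$$
By the second property and this sequence for $Y$, we can change $(w,w')$ by a class coming from $H_2(Y)$ so that $w$ and $w'$ vanish in $H_2(A)$ and $H_2(A')$. Then $w$ and $w'$ are spherical.

Write a basis of $H_2(\Sigma)$ in this way as $w_1+w_1',\dots,w_r+w_r'$. Represent the classes $w_j$ by disjoint embedded spheres in $\Int W$ and join them to $Y$ by thin tubes. This gives disjoint properly embedded $2$-discs in $W$ whose boundaries bound small discs in $Y$. Remove tubular neighborhoods of these discs from $W$ and add them to $W'$. The hypersurface $Y$ changes by surgeries along contractible circles, so it still has type $(G,c)$. All the classes $w_j+w_j'$ are now spherical in $W'$.

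{\sl Returning to the sphere.} Represent these classes by disjoint embedded $2$-spheres in $\Int W'$. Their normal bundles are trivial because $\Sigma$ is spin. Surgery along them gives a simply connected closed manifold $\Sigma'\supset Y$. Since the classes form a basis of $H_2(\Sigma)$, we have $H_j(\Sigma')=0$ for $1\leq j\leq N-4$.

If $N\geq8$, Poincar\'e duality shows that $\Sigma'$ is a homotopy sphere. If $N=6$, the group $H_3(\Sigma')$ is free and $\chi(\Sigma')=\chi(\Sigma)-2r=2$, so the same is true. By the $h$-cobordism theorem, the complement of a point in $\Sigma'$ is diffeomorphic to $\R^N$.
\end{proof}

\subsection{A solvable group and its endomorphism}\label{sec:group}

Let $k\geq5$. Consider the finitely presented group
$$\Gamma:=\langle a_1,\dots,a_k,t\mid[a_i,a_j]=1,\ ta_it^{-1}=a_i^3\rangle=M\rtimes\Z,\qquad M=\Z[\tfrac13]^k.$$
By Zsigmondy's theorem \cite{Zs} there is a prime $\ell$ which divides $3^k-1$ but does not divide $3^j-1$ for $1\leq j<k$. In particular, $\ell$ is odd. For example, $\ell=11$ when $k=5$. Define an endomorphism $e:\Gamma\to\Gamma$ by $e(t)=t$ and $e(a_i)=a_i^\ell$.

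\begin{lemma}\label{lm:group}
\begin{enumerate}
\item[(i)] $\Gamma$ has trivial center and is residually a finite $2$-group.
\item[(ii)] The elements $t,a_1,\dots,a_k$ give a basis of $H_1(\Gamma;\F)$, and $H^2(\Gamma;\F)$ is spanned by products of classes of degree $1$.
\item[(iii)] The image of $e$ normally generates $\Gamma$, and $e$ induces isomorphisms on $H_j(\Gamma)$ for $j<k$.
\item[(iv)] There is a non-zero class $\kappa\in H_k(\Gamma)$ of odd order such that $e_*\kappa=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) A central element acts trivially on $M$, so it lies in $M$. It is also fixed by multiplication by $3$, so it is trivial. The quotients $(\Z/2^s)^k\rtimes\Z/2^s$, $s\geq1$, separate the elements of $\Gamma$.

(ii) The first statement follows from the presentation. The ring $H^*(M;\F)$ is an exterior algebra on $k$ classes of degree $1$, and these classes extend to $\Gamma$. The second statement now follows from the Leray--Hirsch theorem for the fibration $BM\to B\Gamma\to S^1$.

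(iii), (iv) The normal closure of $e(\Gamma)$ contains $t$, $[t,M]=2M$ and $\ell M$, so it equals $\Gamma$. For $j\geq1$ the group $H_j(M)=\Lambda^jM$ is a free $\Z[\frac13]$-module of rank $\binom kj$. On this module $t$ acts by $3^j$ and $e$ acts by $\ell^j$. The Wang sequence gives
$$H_1(\Gamma)=\Z\oplus(\Z/2)^k,\qquad H_j(\Gamma)=\big(\Z/(3^j-1)\big)^{\binom kj}\quad\text{for }j\geq2.$$
The map $e_*$ is the identity for $j=1$ and multiplication by $\ell^j$ for $j\geq2$. By the choice of $\ell$ it is invertible for $j<k$. For $\kappa$ we take an element of order $\ell$ in $H_k(\Gamma)=\Z/(3^k-1)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:onto}, the fundamental group of a contact type hypersurface in $\R^{2n}\subset S^{2n}$ surjects onto that of one of its complementary regions. The type of a manifold is a homotopy invariant. Hence Theorem \ref{thm:main} is a consequence of the following statement with $N=2n$.

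\begin{thm}\label{thm:top}
Let $N\geq6$ be even. There are finitely presented groups $G$, with arbitrarily large first Betti number, and classes $c\in H_{N-1}(G)$ such that
\begin{itemize}
\item $\R^N$ contains a hypersurface of type $(G,c)$;
\item if $S^N=W\cup_YW'$ for a hypersurface $Y$ of type $(G,c)$, then neither $\pi_1(Y)\to\pi_1(W)$ nor $\pi_1(Y)\to\pi_1(W')$ is surjective.
\end{itemize}
\end{thm}

The group $G$ will contain two copies of $\Gamma$, and $c$ will consist of two parts. The first part forces one copy of $\Gamma$ to inject into $\pi_1(W)$ and the other into $\pi_1(W')$. The second part prevents these copies from splitting off as direct factors, as they would in the surjective case.

\subsection{Torus classes}

Let $\Gamma$, $e$ and $\kappa$ be as in Section \ref{sec:group}, with $k=N-1$. For a large integer $d$ let $G_1$ and $G_2$ be two copies of $\Gamma\times\Z^d$, and set
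$$G:=G_1\times G_2.$$
Then $b_1(G)=2d+2$. We denote by $\Gamma_i\subset G_i$ the copy of $\Gamma$ and by $\rho_i:G\to\Gamma$ the projection to it.

Let $S_i=\{t,a_1,\dots,a_k,z_1,\dots,z_d\}$ be the generating set of $G_i$, where $z_1,\dots,z_d$ is a basis of $\Z^d$. Denote
$$V_i:=H^1(G_i;\F),\qquad V:=H^1(G;\F)=V_1\oplus V_2,\qquad h:=\dim V_i=d+N.$$
We view $S_1\sqcup S_2$ as a basis of the dual space $V^*$, and write $g^*$ for the elements of the dual basis of $V$. By the K\"unneth formula
\begin{equation}\label{eq:kunneth}
H^2(G;\F)=H^2(G_1;\F)\oplus(V_1\otimes V_2)\oplus H^2(G_2;\F).
\end{equation}
By Lemma \ref{lm:group}(ii), the summand $H^2(G_i;\F)$ is spanned by products of elements of $V_i$.

Call a subset $I\subset S_i$ \emph{admissible} if it has $N-2$ elements, of which at most one is not among $z_1,\dots,z_d$. If $I\subset S_i$ is admissible and $g\in S_{3-i}$, then the elements of $\{g\}\cup I$ commute. After ordering them we get a homomorphism $\Z^{N-1}\to G$. We call the image $c(g,I)\in H_{N-1}(G)$ of the fundamental class of $T^{N-1}$ a \emph{torus class}.

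Let $\phi_{g,I}\in\Lambda^{N-1}V^*$ be the exterior product of the elements of $\{g\}\cup I$. The cohomology of a torus is an exterior algebra, so
\begin{equation}\label{eq:pairing}
\langle v_1\cup\dots\cup v_{N-1},c(g,I)\rangle=\phi_{g,I}(v_1\wedge\dots\wedge v_{N-1}),\qquad v_1,\dots,v_{N-1}\in V.
\end{equation}
Let $\Phi\subset\Lambda^{N-1}V^*$ be the span of all the forms $\phi_{g,I}$.

\begin{lemma}\label{lm:form}
For all sufficiently large $d$ there is a form $\phi\in\Phi$ with the following properties.
\begin{enumerate}
\item[(i)] If $\phi$ vanishes on a subspace $U\subset V$ with $\dim U\geq h$, then $U=V_1$ or $U=V_2$.
\item[(ii)] For every non-zero $y\in V_1\otimes V_2\subset\Lambda^2V$ and each $i=1,2$ there is $\mu\in\Lambda^{N-3}V_i$ with $\phi(y\wedge\mu)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $\phi$ uniformly at random in the finite vector space $\Phi$. A linear map of rank $m$ on $\Phi$ vanishes at $\phi$ with probability $2^{-m}$.

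Let $U\neq V_1,V_2$ be a subspace of dimension $\geq h$. Its projections to $V_1$ and $V_2$ are both non-zero, and one of them, say the first, has dimension $\geq h/2$. Hence the restrictions to $U$ of $z_1,\dots,z_d\in S_1$ span a subspace $P\subset U^*$ of dimension at least $r:=\lceil h/2\rceil-N$. Moreover, $g|_U\neq0$ for some $g\in S_2$. The image of the restriction map $\Phi\to\Lambda^{N-1}U^*$ contains $g|_U\wedge\Lambda^{N-2}P$, so this map has rank at least $\binom{r-1}{N-2}$. The space $V$ has at most $2^{4h^2}$ subspaces.

Now fix $y\neq0$ and $i$, say $i=1$. Write $y=\sum_{g\in S_2}v_g\otimes g^*$ and choose $g$ with $v_g\neq0$. Let $\Psi\subset\Lambda^{N-2}V_1^*$ be spanned by the monomials which correspond to admissible subsets of $S_1$. Then $g\wedge\Psi\subset\Phi$, and
$$(g\wedge\psi)(y\wedge\mu)=\psi(v_g\wedge\mu)\qquad\text{for }\psi\in\Psi,\ \mu\in\Lambda^{N-3}V_1.$$
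Let $D\subset V_1$ be the span of $z_1^*,\dots,z_d^*$. The space $v_g\wedge\Lambda^{N-3}D$ has dimension at least $\binom{d-1}{N-3}$. It lies in the span of the monomials dual to the admissible ones, which is perfectly paired with $\Psi$. Hence the map $\Phi\to(\Lambda^{N-3}V_1)^*$ given by $\phi\mapsto\phi(y\wedge\cdot\,)$ has rank at least $\binom{d-1}{N-3}$. There are fewer than $2^{h^2+1}$ pairs $(y,i)$.

Altogether, the probability that (i) or (ii) fails is at most
$$2^{\,4h^2-\binom{r-1}{N-2}}+2^{\,h^2+1-\binom{d-1}{N-3}}.$$
Since $N\geq6$, both binomial coefficients grow at least cubically in $d$, while $h^2$ grows quadratically. So the probability is less than $1$ for large $d$.
\end{proof}

Fix such $d$ and $\phi$. Write $\phi$ as a sum of forms $\phi_{g,I}$, and let $c_0$ be the sum of the corresponding torus classes. Let $\kappa_i\in H_{N-1}(G)$ be the image of $\kappa$ under the inclusion $\Gamma_i\subset G$, and define
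$$c:=c_0+\kappa_1+\kappa_2.$$
The classes $\kappa_i$ have odd order, so \eqref{eq:pairing} gives
\begin{equation}\label{eq:phi}
\langle v_1\cup\dots\cup v_{N-1},c\rangle=\phi(v_1\wedge\dots\wedge v_{N-1}),\qquad v_1,\dots,v_{N-1}\in V.
\end{equation}
Every admissible set contains some $z_j$, and $\rho_i(z_j)=1$. Hence $(\rho_i)_*$ kills all torus classes, and
\begin{equation}\label{eq:kappa}
(\rho_i)_*c=\kappa\neq0,\qquad i=1,2.
\end{equation}

\subsection{Construction of the hypersurface}

Let $\wh e:=e\times\mathrm{Id}$ be the induced endomorphism of $\Gamma\times\Z^d$. Take $A=G_1$ and $A'=G_2$, and define
$$\alpha(g_1,g_2):=\wh e(g_1),\qquad\alpha'(g_1,g_2):=\wh e(g_2).$$
Let $\mathcal Z$ and $\delta$ be as in Section \ref{sec:realize}.

\begin{lemma}\label{lm:image}
The space $\mathcal Z$ is $2$-connected, and $c$ lies in the image of $\delta$.
\end{lemma}

\begin{proof}
The group $\pi_1(\mathcal Z)$ is the quotient of $A*A'$ by the relations $\alpha(g)=\alpha'(g)$, $g\in G$. Taking $g\in G_1$ and $g\in G_2$, we see that these relations kill the image of $\wh e$ in both factors. So $\pi_1(\mathcal Z)=1$ by Lemma \ref{lm:group}(iii). By the same lemma and the K\"unneth formula, $\wh e$ is an isomorphism on $H_1$ and $H_2$. Hence $H_j(G)\to H_j(A)\oplus H_j(A')$ is bijective for $j=1$ and surjective for $j=2$. This gives $H_2(\mathcal Z)=0$.

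The image of $\delta$ is a subgroup, so we can treat the summands of $c$ separately.

Consider a torus class $c(g,I)$, say with $I\subset S_1$ and $g\in S_2$. On the corresponding group $\Z^{N-2}\times\Z$, the homomorphism $\alpha$ factors through the first factor and $\alpha'$ through the second. Hence the double mapping cylinder $\mathcal Z_0$ of the projections
$$T^{N-2}\longleftarrow T^{N-2}\times S^1\longrightarrow S^1$$
maps to $\mathcal Z$, and its middle level represents $\pm c(g,I)$. Embed $T^{N-2}$ as a hypersurface in $\R^{N-1}\subset S^N$. The region which it bounds in $\R^{N-1}$ is a Seifert hypersurface. This hypersurface frames a tubular neighborhood $T^{N-2}\times D^2\subset S^N$, and it defines a map from the exterior to $S^1$ which extends the projection $T^{N-2}\times\p D^2\to S^1$. Together with the projection $T^{N-2}\times D^2\to T^{N-2}$, this gives a map $S^N\to\mathcal Z_0$ which is the identity on the middle level. So $c(g,I)$ is in the image of $\delta$.

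It remains to treat $\kappa_1$, the case of $\kappa_2$ being symmetric. On $\Gamma_1$ the homomorphism $\alpha$ equals $e$ and $\alpha'$ is trivial. Hence the mapping cone $\mathcal C$ of the map $B\Gamma\to B\Gamma$ induced by $e$ maps to $\mathcal Z$, compatibly with the decompositions. By Lemma \ref{lm:group}(iii) the space $\mathcal C$ is $(k-1)$-connected. Therefore the Hurewicz map $\pi_{k+1}(\mathcal C)\to H_{k+1}(\mathcal C)$ is surjective. The image of the boundary map $H_{k+1}(\mathcal C)\to H_k(\Gamma)$ is the kernel of $e_*$, which contains $\kappa$. Since $k+1=N$, the class $\kappa_1$ is in the image of $\delta$.
\end{proof}

The next proposition is where the choice of $\phi$ is used.

\begin{prop}\label{prop:inject}
Let $Y\subset S^N$ be any hypersurface of type $(G,c)$, and let $W$ be either of the two domains which it bounds. Then the inclusion homomorphism $\iota:G=\pi_1(Y)\to\pi_1(W)$ is injective on $G_1$ or on $G_2$.
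\end{prop}

We postpone its proof to the last subsection.

\begin{proof}[Proof of Theorem \ref{thm:top}, assuming Proposition \ref{prop:inject}]
A hypersurface of type $(G,c)$ in $\R^N$ exists by Lemmas \ref{lm:realize} and \ref{lm:image}. The number $b_1(G)=2d+2$ can be made arbitrarily large.

Now let $Y\subset S^N$ be any hypersurface of this type and $W$ either of its sides. By Proposition \ref{prop:inject}, the homomorphism $\iota$ is injective on $\Gamma_i$ for some $i$. Write $G=\Gamma_i\times K$ with $K=\ker\rho_i$, and suppose that $\iota$ is surjective. Then the subgroups $\iota(\Gamma_i)$ and $\iota(K)$ commute and generate $\pi_1(W)$. Their intersection is central in $\iota(\Gamma_i)\cong\Gamma$, so it is trivial by Lemma \ref{lm:group}(i). Thus $\pi_1(W)=\iota(\Gamma_i)\times\iota(K)$, and $\rho_i$ factors through $\iota$.

Consequently the map $Y\to B\Gamma$ induced by $\rho_i$ extends over $W$. Since $Y=\p W$, we get $(\rho_i)_*c=0$. This contradicts \eqref{eq:kappa}.
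\end{proof}

\subsection{Proof of Proposition \ref{prop:inject}}

In this subsection cohomology is taken with coefficients in $\F$. Let $S^N=W\cup_YW'$. For $j=1,2$ the Mayer--Vietoris sequence shows that $H^j(W)$ and $H^j(W')$ restrict injectively to $Y$, and that their images $R^j$ and $Q^j$ satisfy
$$H^j(Y)=R^j\oplus Q^j.$$
The map $Y\to BG$ is $2$-connected, so we can identify $H^1(Y)$ with $V$ and view $H^2(G)$ as a subspace of $H^2(Y)$. Note that a class of degree $N-1$ which extends over $W$ or over $W'$ vanishes on $[Y]$.

\begin{lemma}\label{lm:sides}
For one of the indices $i=1,2$ we have $R^1=V_i$ and $R^2\cap H^2(G)=H^2(G_i)$.
\end{lemma}

\begin{proof}
By \eqref{eq:phi} the form $\phi$ vanishes on $R^1$ and on $Q^1$. One of these two subspaces has dimension $\geq h$, so by Lemma \ref{lm:form}(i) it is $V_1$ or $V_2$. Then the other one has dimension $h$, and the lemma applies to it as well. As the properties of $\phi$ are symmetric in the indices, we may assume that $R^1=V_1$ and $Q^1=V_2$.

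The space $H^2(G_i)$ is spanned by products of elements of $V_i$. Hence
$$H^2(G_1)\subset R^2,\qquad H^2(G_2)\subset Q^2.$$
Take $x\in R^2\cap H^2(G)$ and decompose it according to \eqref{eq:kunneth} as $x=x_1+y+x_2$. Then $y+x_2\in R^2$. If $\mu$ is a product of $N-3$ elements of $V_1$, then $(y+x_2)\cup\mu$ extends over $W$, so it vanishes on $c$.

The class $x_2\cup\mu$ is a sum of products with exactly two factors from $V_2$. On the other hand, each monomial of $\phi$ contains either $1$ or $N-2\geq4$ elements of $S_2$. So $\langle x_2\cup\mu,c\rangle=0$ by \eqref{eq:phi}, and therefore $\phi(y\wedge\mu)=0$ for all such $\mu$. By Lemma \ref{lm:form}(ii) we get $y=0$. Then $x_2\in R^2\cap Q^2=0$, and $x=x_1\in H^2(G_1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:inject}]
Let $i$ be given by Lemma \ref{lm:sides}, and denote $\Pi:=\pi_1(W)$. Since $H^1(\Pi)=H^1(W)$ and $R^1=V_i$, the homomorphism $\iota|_{G_i}:G_i\to\Pi$ induces an isomorphism $H^1(\Pi)\to H^1(G_i)$.

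The composition $H^2(\Pi)\to H^2(W)\to H^2(Y)$ is injective, and it factors through $\iota^*:H^2(\Pi)\to H^2(G)$. So its image lies in $R^2\cap H^2(G)$, which is the summand $H^2(G_i)$ of \eqref{eq:kunneth}. Restriction to the subgroup $G_i$ is injective on this summand. Hence $\iota|_{G_i}$ induces an injection $H^2(\Pi)\to H^2(G_i)$.

Dually, $\iota|_{G_i}$ is an isomorphism on $H_1(\,\cdot\,;\F)$ and an epimorphism on $H_2(\,\cdot\,;\F)$. By Lemma \ref{lm:group}(i) the group $G_i=\Gamma\times\Z^d$ is residually a finite $2$-group. Theorem \ref{thm:stallings} now shows that $\iota|_{G_i}$ is injective.
\end{proof}

\end{document}
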